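\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathcal H}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}

\begin{document}
\title[Unique continuation of CR functions]{Unique continuation of CR functions from a noncharacteristic submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a CR function which vanishes to infinite order along a smooth noncharacteristic submanifold $\Lambda$ of a smooth generic manifold $M\subset\C^n$ vanishes near $\Lambda$. When $M$ is a hypersurface, a curve of class $C^s$ with $s>\frac n2$ suffices. For $1\le s<\frac n2$ uniqueness fails on the sphere.
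\end{abstract}
\maketitle

\section{Introduction}
Pinchuk shows in \cite{P74} that a holomorphic function is determined by its boundary values on a generic submanifold, which has dimension at least $n$. Rosay \cite{R86} and Baouendi and Treves \cite{BT88} study whether dimension can be traded for order of vanishing. The question, usually attributed to Treves, is the following. A CR function on $M$ vanishes to infinite order along a submanifold $\Lambda$ transversal to the complex tangent bundle, for instance along a transversal curve in a hypersurface. Must it vanish near $\Lambda$?

These papers give a positive answer under an assumption of analyticity, such as that $\Lambda$ is cut out on $M$ by a complex submanifold. For a smooth curve in a hypersurface, Daghighi \cite{D18} obtains uniqueness under an extra assumption on the function $f$. Namely, in a double cone at each point $q$ of the curve, either the values of $f$ are confined to a half-plane or a double sector, or $|f(z)|^{|z-q|}\to0$. As far as we know, the question has remained open without such assumptions.

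Two curves in the unit sphere of $\C^2$ show what is involved. The circle $(\cos t,\sin t)$ is complex tangential, and $\exp(-(1-z_1^2-z_2^2)^{-1/2})$ vanishes to infinite order on it. Thus transversality is needed. The circle $(e^{it},0)$ is transversal. If $f$ is holomorphic in the ball, smooth up to the boundary and flat along this circle, then each $\partial_{z_2}^jf(\cdot,0)$ has zero boundary values, and so $f=0$. This argument needs an analytic disc with boundary on the curve, and a smooth curve has in general no such disc.

We give a positive answer in every codimension, with no assumption on the Levi form, the type or the minimality of $M$. We also find that the smoothness required of $\Lambda$ grows with the dimension. For hypersurfaces of $\C^n$ the critical exponent is $\frac n2$.

The method resembles the one by which Baracco and Pinton \cite{BP10} propagate extendibility to the vertex of a sector. A disc has to be good only in the direction normal to $M$. Its complex tangential components may be singular, provided that the flatness of $M$ compensates, and the boundary datum read from the disc is then stable under approximation. In \cite{BP10} the singularity is a corner of exponent $\alpha$, the manifold is flat of order $k$, and the balance is $k\alpha>1$. Here the singularity is a failure of analyticity: we attach to a $C^s$ curve a disc whose $\bar\partial$ has no normal component and vanishes to order $s-1$ at the boundary. The balance is $ks>n$. Almost analytic discs along a transversal curve go back to Nagel and Rudin \cite{NR78}.

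The second ingredient is the H\"ormander--Bombieri use of a singular weight to force vanishing (see \cite[\S4.4]{H90}). We do not restrict the flat function $F$ to the disc. We use $|F|^{-2\epsilon}$ as a weight, and produce in this way holomorphic functions which vanish along the curve and converge to $1$. The disc shows that this cannot happen.

We fix some terminology. Smooth means $C^\infty$, and $C^s=C^{[s],s-[s]}$. Let $M\subset\C^n$ be generic and let $T^cM=TM\cap iTM$. A submanifold $\Lambda\subset M$ is \emph{noncharacteristic} if
$$T_q\Lambda+T^c_qM=T_qM\quad\text{for all }q\in\Lambda.$$
A noncharacteristic curve in a hypersurface is called \emph{transversal}. A function $f$ is \emph{flat along} $\Lambda$ if each point of $\Lambda$ has a neighborhood in which, wherever $f$ is defined,
$$|f(z)|\le C_l\dist(z,\Lambda)^l\quad\text{for all }l\ge0.$$
For smooth $f$ this says that all derivatives vanish on $\Lambda$.

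\begin{Thm}[Unique continuation from a noncharacteristic submanifold]\label{main}
Let $M\subset\C^n$, $n\ge2$, be a smooth generic submanifold and let $\Lambda\subset M$ be a smooth noncharacteristic submanifold. Then every continuous CR function on $M$ which is flat along $\Lambda$ vanishes in a neighborhood of $\Lambda$.

It suffices that $\Lambda$ be of class $C^s$ with $s>n+1$ or, when $M$ is a hypersurface, with $s>\frac n2$.
\end{Thm}

\begin{Thm}[Sharpness of the exponent]\label{sharp}
Let $n\ge3$ and $1\le s<\frac n2$. There are an embedded closed transversal curve $\gamma$ of class $C^s$ in the unit sphere of $\C^n$ and a function $f\not\equiv0$, holomorphic in the ball and smooth on its closure, which is flat along $\gamma$.
\end{Thm}

Theorem~\ref{main} rests on a statement for wedges, in which a single curve is enough in any codimension.

\begin{Thm}\label{wedge}
Let $\rho_1,\dots,\rho_d$ be real $C^2$ functions in a neighborhood $U$ of $p\in\C^n$, and let $W=\{z\in U:\rho_1<0,\dots,\rho_d<0\}$ be connected. Let $\gamma$ be an embedded arc of class $C^s$, $s>1$, with $\gamma(0)=p$ and
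\begin{equation}\label{inward}
\rho_j\circ\gamma=0,\qquad d\rho_j(p)(i\gamma'(0))<0,\qquad j=1,\dots,d.
\end{equation}
Assume one of the following:
\begin{enumerate}
\item[(a)] $s>n+1$;
\item[(b)] $d=1$ and $s>\frac n2$;
\item[(c)] $d=1$, $\rho_1$ is plurisubharmonic and, for some $k\ge2$ with $s>\frac nk$,
\begin{equation}\label{kflat}
|\rho_1(q+\xi)|\le C|\xi|^k\quad\text{for $q\in\gamma$ and small $\xi\in\ker\partial\rho_1(q)$}.
\end{equation}
\end{enumerate}
Then every holomorphic function in $W$ which is flat along $\gamma$ is zero.
\end{Thm}

We do not decide the endpoint $s=\frac n2$, and we do not claim that the exponent in (a), or in (c) for $k>2$, is optimal.

In \S2 we attach a disc to $\gamma$. In \S3 we show that the boundary mean along this disc is continuous on a weighted Bergman space. In \S4 we approximate the constant $1$ in that space and prove Theorem~\ref{wedge}. Theorem~\ref{sharp} is proved in \S5, which is independent of the rest. In \S6 we pass from wedges to CR manifolds and to locally integrable structures.

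\section{Almost analytic discs attached to a curve}
In \S\S2--4 we are in the setting of Theorem~\ref{wedge}. We decrease $s$ so that it is finite and not an integer. The symbols $\lesssim$ and $\approx$ denote one-sided and two-sided bounds up to positive constants, and $\langle\partial\rho,v\rangle=\sum_j\rho_{z_j}v_j$.

\subsection{The functional space $\HH$}
Harvey and Wells prove in \cite{HW72} that a totally real submanifold of class $C^1$ is locally the zero set of a nonnegative strictly plurisubharmonic function of class $C^2$. Let $\rho_\gamma$ be such a function for $\gamma$. In cases (a) and (b) we shrink $U$ and replace each $\rho_j$ by $\rho_j+C\rho_\gamma$ with $C$ large. The new wedge is contained in $W$, and \eqref{inward} is preserved because $d\rho_\gamma=0$ on $\gamma$. So from now on all the $\rho_j$ are plurisubharmonic. Since \eqref{kflat} always holds with $k=2$, case (b) is treated together with (c).

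Let $R>0$ be so small that $\overline{B(p,R)}\subset U$ and no $d\rho_j$ vanishes on this closed ball. Put $\rho_0=|z-p|^2-R^2$. Let $D$ be the component of $\{\rho_0<0,\dots,\rho_d<0\}$ which contains $p+it\gamma'(0)$ for small $t>0$. On $D$ we define
$$\delta=\Big(\sum_{j=0}^d\frac1{|\rho_j|}\Big)^{-1}\approx\min_j|\rho_j|,\qquad\psi=-\log\delta.$$
The function $(\sum_j1/t_j)^{-1}$ is convex on the negative orthant and has positive partial derivatives. Hence $-\delta$ is strictly plurisubharmonic. It follows that $\psi$ is a strictly plurisubharmonic $C^2$ exhaustion of $D$, and that
\begin{equation}\label{self}
i\partial\psi\wedge\bar\partial\psi\le i\partial\bar\partial\psi.
\end{equation}

We fix $a\in(0,1)$. In case (a) it is arbitrary. In case (c) we require
\begin{equation}\label{balance}
b:=2\Big(s-\frac nk\Big)-2+a>-1,
\end{equation}
which is possible exactly because $ks>n$. We denote by $\HH$ the space of holomorphic functions $g$ in $D$ with
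$$\|g\|^2=\int_D|g|^2\delta^{-a}<\infty.$$
Since $a<1$ and $\delta^{-a}\le\sum_j|\rho_j|^{-a}$, the constants belong to $\HH$.

\subsection{Attaching discs with analytic normal component}
We write $\tau=x+iy$ and $\Delta_r^+=\{|\tau|<r,\ y>0\}$. We need the following classical theorem; see \cite[Chapters 5 and 15]{AIM09}.

\begin{Thm}[Beltrami equation]\label{beltrami}
Let $\mu$ be H\"older continuous with compact support in $\C$ and $\sup|\mu|<1$. There is a unique quasiconformal homeomorphism $\kappa$ of $\C$ which fixes $0$ and $1$ and solves $\partial_{\bar\tau}\kappa=\mu\,\partial_\tau\kappa$. It is an orientation preserving $C^1$ diffeomorphism.
\end{Thm}

\begin{Pro}\label{disc}
There are $r>0$ and a $C^1$ map $A:\overline{\Delta_r^+}\to U$ such that
\begin{enumerate}
\item[(i)] $A(0)=p$, $A([-r,r])\subset\gamma$, and $\partial_\tau A(0)$ is a positive multiple of $\gamma'(0)$;
\item[(ii)] $|\partial_{\bar\tau}A|\lesssim y^{s-1}$;
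\item[(iii)] $\langle\partial\rho_1\circ A,\partial_{\bar\tau}A\rangle=0$.
\end{enumerate}
\end{Pro}

\begin{proof}
Choose a complex valued $\phi\in C_c^\infty(-1,1)$ with $\int t^j\phi\,dt=i^j$ for $0\le j\le[s]$. For small $\tau$ set
$$A_0(\tau)=\int\gamma(x+yt)\phi(t)\,dt.$$
Then $A_0$ is of class $C^s$, it equals $\gamma$ on the real axis, and
$$2\partial_{\bar\tau}A_0=\int\gamma'(x+yt)(1+it)\phi(t)\,dt.$$
The moments of $(1+it)\phi$ vanish up to order $[s]-1$. Taylor's formula for $\gamma'$ therefore gives $|\partial_{\bar\tau}A_0|\lesssim|y|^{s-1}$.

We remove the normal part of this error by a change of parameter. By \eqref{inward}, $\langle\partial\rho_1(p),\gamma'(0)\rangle\ne0$. For $y\ge0$ put
$$\mu=\theta\,\frac{\langle\partial\rho_1\circ A_0,\partial_{\bar\tau}A_0\rangle}{\langle\partial\rho_1\circ A_0,\partial_\tau A_0\rangle},$$
where $\theta$ is a cut-off function, equal to $1$ near $0$, with support so small that $|\mu|\le\frac12$. We have $|\mu|\lesssim y^{s-1}$. So the rule $\mu(\bar\tau)=\overline{\mu(\tau)}$ extends $\mu$ to a H\"older function on $\C$.

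Let $\kappa$ be given by Theorem~\ref{beltrami}. By uniqueness it commutes with conjugation. Hence it is increasing on $\R$, it preserves the upper half-plane, and $\Im\kappa\approx y$ there near $0$. Set $A=A_0\circ\kappa^{-1}$. The chain rule gives
$$\partial_{\bar\tau}A_0-\mu\,\partial_\tau A_0=(1-|\mu|^2)\,\overline{\partial_\tau\kappa}\,(\partial_{\bar\tau}A)\circ\kappa.$$
The left side is $O(y^{s-1})$ and, near $0$, it is annihilated by $\partial\rho_1\circ A_0$. This proves (ii) and (iii), and (i) follows.
\end{proof}

\section{Boundary means along the attached disc}
By (i), (ii) and \eqref{inward} we have $\partial_y(\rho_j\circ A)(0)<0$ for $j\ge1$. Thus, for small $r$,
$$-\rho_j(A(\tau))\approx y\quad\text{in }\Delta_r^+,\qquad j=1,\dots,d.$$
For small $r$ and $c>0$, the ball $B_\tau=B(A(\tau),cy)$ is therefore contained in $D$. The mean value and Cauchy inequalities on $B_\tau$ give
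\begin{equation}\label{crude}
|g(A(\tau))|+y\,|\partial g(A(\tau))|\lesssim y^{-n}\|g\|,\qquad g\in\HH.
\end{equation}

When $d=1$ there is more room in the complex tangential directions. Write $\rho=\rho_1$ and $H_\tau=\ker\partial\rho(A(\tau))$, and define
$$Q_\tau=\{A(\tau)+\xi'+\xi'':\ \xi'\in H_\tau,\ |\xi'|<cy^{1/k},\ \xi''\perp H_\tau,\ |\xi''|<cy\}.$$

\begin{Lem}\label{boxes}
In case {\rm(c)}, if $r$ and $c$ are small, then $Q_\tau\subset D$ and $\delta\approx y$ on $Q_\tau$. Moreover, for each $z\in D$ the set $\{\tau\in\Delta_r^+:z\in Q_\tau\}$ has area $\lesssim\delta(z)^2$.
\end{Lem}

\begin{proof}
Let $z=A(\tau)+\xi'+\xi''\in Q_\tau$ and $q=A(x)\in\gamma$, so that $|A(\tau)-q|\lesssim y$. The orthogonal projection $\xi$ of $\xi'$ on $\ker\partial\rho(q)$ satisfies $|\xi-\xi'|\lesssim y|\xi'|$. Since $\rho$ is $C^2$ and $\rho(q)=0$,
$$|\rho(A(\tau)+\xi)-\rho(A(\tau))-\rho(q+\xi)|\lesssim y|\xi|.$$
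By \eqref{kflat} we get
$$|\rho(z)-\rho(A(\tau))|\lesssim|\xi'|^k+y|\xi'|+|\xi''|\lesssim cy,$$
with constants independent of $c\le1$. This gives the first assertion.

The map $A$ is $C^1$, its differential at $0$ is complex linear, and $\langle\partial\rho(p),\partial_\tau A(0)\rangle\ne0$. Hence, for small $r$,
$$|\tau-\tau'|\lesssim|\langle\partial\rho(A(\tau)),A(\tau)-A(\tau')\rangle|.$$
If $z\in Q_\tau\cap Q_{\tau'}$, the bracket on the right equals
\begin{multline*}
\langle\partial\rho(A(\tau)),A(\tau)-z\rangle+\langle\partial\rho(A(\tau')),z-A(\tau')\rangle\\
+\langle\partial\rho(A(\tau))-\partial\rho(A(\tau')),z-A(\tau')\rangle.
\end{multline*}
The first two terms are $O(\delta(z))$ and the third is $O(c|\tau-\tau'|)$. For small $c$ we conclude that $|\tau-\tau'|\lesssim\delta(z)$.
\end{proof}

From now on $r$ and $c$ are fixed.

\begin{Pro}\label{dbar}
For every $g\in\HH$ we have
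$$\iint_{\Delta_r^+}|\partial_{\bar\tau}(g\circ A)|\,dx\,dy\lesssim\|g\|.$$
\end{Pro}

\begin{proof}
Since $g$ is holomorphic, $\partial_{\bar\tau}(g\circ A)=\langle\partial g\circ A,\partial_{\bar\tau}A\rangle$. In case (a) this is $O(y^{s-n-2}\|g\|)$ by (ii) and \eqref{crude}, and $s-n-2>-1$.

In case (c), the volume of $Q_\tau$ is $\approx y^{2+2(n-1)/k}$. Cauchy's inequality on $Q_\tau$ gives
$$|\langle\partial g(A(\tau)),v\rangle|^2\lesssim|v|^2\,y^{-2-2n/k}\int_{Q_\tau}|g|^2,\qquad v\in H_\tau.$$
By (iii) we may take $v=\partial_{\bar\tau}A(\tau)$. With $b$ as in \eqref{balance}, (ii) and Lemma~\ref{boxes} yield
$$y^{-b}\,|\partial_{\bar\tau}(g\circ A)|^2\lesssim\int_{Q_\tau}|g|^2\delta^{-a-2}.$$
We integrate in $\tau$. By Fubini's theorem and the area bound of Lemma~\ref{boxes},
$$\iint_{\Delta_r^+}y^{-b}\,|\partial_{\bar\tau}(g\circ A)|^2\,dx\,dy\lesssim\|g\|^2.$$
Since $b>-1$, the function $y^b$ is integrable, and the Cauchy--Schwarz inequality concludes the proof.
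\end{proof}

Fix $\chi\in C_c^\infty(\{|\tau|<r\})$ with $\int_\R\chi\,dx=1$ and $|\partial_{\bar\tau}\chi|\lesssim|y|^n$. For instance, take a bump function $\chi_0(x)$ of integral $1$ and multiply $\sum_{j\le n}\chi_0^{(j)}(x)(iy)^j/j!$ by a cut-off function of $y$.

\begin{Thm}\label{mean}
For every $g\in\HH$ the limit
$$\ell(g)=\lim_{y\to0^+}\int\chi(x+iy)\,g(A(x+iy))\,dx$$
exists. The linear functional $\ell$ is continuous on $\HH$, and $\ell(1)=1$.
\end{Thm}

\begin{proof}
By Stokes' formula, the integral equals $2i$ times the area integral, over the part of $\Delta_r^+$ above height $y$, of
$$\chi\,\partial_{\bar\tau}(g\circ A)+(g\circ A)\,\partial_{\bar\tau}\chi.$$
By Proposition~\ref{dbar} and \eqref{crude}, this function has norm $\lesssim\|g\|$ in $L^1(\Delta_r^+)$.
\end{proof}

\section{Approximation of constants by flat functions}
We use Berndtsson's form of the Donnelly--Fefferman estimate \cite{B96}; see also \cite{Bl04}.

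\begin{Thm}[Berndtsson]\label{berndtsson}
Let $D$ be a bounded pseudoconvex domain and $\varphi$ a plurisubharmonic function on $D$. Let $\psi\in C^2(D)$ be strictly plurisubharmonic and satisfy \eqref{self}, and let $0<a<1$. For every $\bar\partial$-closed $(0,1)$-form $\alpha$ there is a solution of $\bar\partial u=\alpha$ with
$$\int_D|u|^2e^{a\psi-\varphi}\le C_a\int_D|\alpha|^2_{i\partial\bar\partial\psi}\,e^{a\psi-\varphi},$$
provided that the right side is finite. The constant depends only on $a$.
\end{Thm}

\begin{Thm}\label{approx}
Let $F\not\equiv0$ be holomorphic in $D$ with $|F|\le1$. There are $g_\nu\in\HH$ and $\epsilon_\nu>0$ such that
$$g_\nu\to1\ \text{ in }\HH,\qquad\int_D|g_\nu|^2|F|^{-2\epsilon_\nu}<\infty.$$
\end{Thm}

\begin{proof}
Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The function $\theta_\nu=\theta(\psi-\nu)$ has compact support in $D$. The form $\bar\partial\theta_\nu$ is supported in $K_\nu=\{\nu\le\psi\le\nu+1\}$, and $|\bar\partial\theta_\nu|_{i\partial\bar\partial\psi}\le\sup|\theta'|$ by \eqref{self}. Put
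$$m_\nu=\int_{\{\psi\ge\nu\}}\delta^{-a}.$$
These numbers are positive and tend to $0$.

Since $F\not\equiv0$, on any given compact set a small negative power of $|F|$ is integrable. Also, $|F|^{-2\epsilon}$ decreases to $1$ almost everywhere as $\epsilon$ decreases to $0$. So we can choose $\epsilon_\nu>0$ such that $|F|^{-2\epsilon_\nu}$ is integrable on $\{\psi\le\nu+1\}$ and
$$\int_{K_\nu}|F|^{-2\epsilon_\nu}\delta^{-a}\le2m_\nu.$$
Theorem~\ref{berndtsson} with $\varphi=2\epsilon_\nu\log|F|$ gives $u_\nu$ with $\bar\partial u_\nu=\bar\partial\theta_\nu$ and
$$\int_D|u_\nu|^2\delta^{-a}\le\int_D|u_\nu|^2|F|^{-2\epsilon_\nu}\delta^{-a}\le Cm_\nu,$$
where $C$ does not depend on $\nu$. The function $g_\nu=\theta_\nu-u_\nu$ is holomorphic, and $\|g_\nu-1\|^2\le2(1+C)m_\nu$. Both $\theta_\nu$ and $u_\nu$ are square integrable against $|F|^{-2\epsilon_\nu}$, and hence so is $g_\nu$.
\end{proof}

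\begin{proof}[Proof of Theorem~\ref{wedge}]
Suppose that $F\not\equiv0$ is holomorphic in $W$ and flat along $\gamma$. Since $W$ is connected, $F\not\equiv0$ in $D$. If $R$ was chosen small, the flatness estimates hold in all of $D$, and $|F|\le1$ there. Let $g_\nu$ be given by Theorem~\ref{approx}.

The points of $B_\tau$ are at distance $\lesssim y$ from $\gamma$. So, for fixed $\nu$ and any $l$,
$$|g_\nu(A(\tau))|^2\lesssim y^{-2n}\,\sup_{B_\tau}|F|^{2\epsilon_\nu}\int_{B_\tau}|g_\nu|^2|F|^{-2\epsilon_\nu}\le C_{\nu,l}\,y^{2(l\epsilon_\nu-n)}.$$
Taking $l>n/\epsilon_\nu$ we see that $\ell(g_\nu)=0$ for every $\nu$. But Theorem~\ref{mean} gives $\ell(g_\nu)\to\ell(1)=1$, a contradiction.
\end{proof}

\section{Curves of non-uniqueness in the sphere}
Let $B$ be the unit ball of $\C^n$, let $S=\partial B$ and $m=n-1$, and write $z\cdot z'=\sum z_jz_j'$. Fix $\sigma$ with $1\le s<\sigma<\frac n2$. The curve of Theorem~\ref{sharp} will be a limit of real analytic curves, each lying on $m$ complex hypersurfaces. At every step the oldest hypersurface is replaced by a new one, along which the function vanishes to higher order.

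\begin{Def}
A system $(\gamma;w_1,\dots,w_m)$ is \emph{admissible} if $\gamma:\R/2\pi\Z\to S$ is a real analytic embedding with $\gamma'\cdot\bar\gamma=i\beta$, $\beta>0$, and the $w_j$ are holomorphic near $\bar B$, vanish on $\gamma$, and have independent differentials there.
\end{Def}

The condition $\beta>0$ says that $\gamma$ is transversal and fixes its orientation. The next lemma expresses the familiar fact that such a curve is locally a maximum modulus set (cf.\ \cite{DS81}).

\begin{Lem}\label{peak}
Let $\gamma$ be as above. There are a neighborhood $V$ of $\gamma$ and a holomorphic map $T:V\to\C/2\pi\Z$ with $T(\gamma(t))=t$ and
\begin{equation}\label{imT}
\Im T(z)\gtrsim\dist(z,\gamma)^2\quad\text{on }V\cap\bar B.
\end{equation}
There are also $c>0$ and, for large integers $\lambda$, functions $Z_\lambda$ holomorphic in a fixed neighborhood of $\bar B$, such that $Z_\lambda-e^{i\lambda T}=O(e^{-c\lambda})$ in a fixed neighborhood of $\gamma$ and
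\begin{equation}\label{gauss}
|Z_\lambda(z)|\lesssim e^{-c\lambda\dist(z,\gamma)^2}\quad\text{for }|z|\le1+1/\lambda.
\end{equation}
\end{Lem}

\begin{proof}
Let $\gamma^*$ be the holomorphic extension of $\bar\gamma$. At $z=\gamma(t)$ the function $z\cdot\gamma^*(t)-1$ vanishes and has $t$-derivative $-i\beta(t)\ne0$. So the equation $z\cdot\gamma^*(T)=1$ defines $T(z)$ in a tubular neighborhood of $\gamma$. Write $T(z)=t+iu$ and expand in $u$:
$$1-z\cdot\overline{\gamma(t)}=u\,(\beta(t)+o(1))\quad\text{as }\dist(z,\gamma)\to0.$$
For $|z|\le1$ the real part of the left side is at least $\frac12|z-\gamma(t)|^2$. This proves \eqref{imT}.

Let $\theta\in C_c^\infty(V)$ be equal to $1$ near $\gamma$. By \eqref{imT} there is a ball $B'\supset\bar B$ such that $\Im T\ge c_0>0$ on $B'\cap\supp\bar\partial\theta$. By H\"ormander's theorem \cite{H90} we can solve $\bar\partial R_\lambda=-e^{i\lambda T}\bar\partial\theta$ in $B'$ with $L^2$ norm $O(e^{-c_0\lambda})$. By the interior estimate for $\bar\partial$, the same bound holds for $\sup|R_\lambda|$ on a fixed neighborhood of $\bar B$. Put $Z_\lambda=\theta e^{i\lambda T}+R_\lambda$. For $z\in\supp\theta$ with $|z|\le1+1/\lambda$, inequality \eqref{imT} holds up to an error $O(1/\lambda)$. This gives \eqref{gauss} for small $c$.
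\end{proof}

\begin{Pro}\label{step}
Let $(\gamma;w_1,\dots,w_m)$ be admissible and put $\tilde w_\lambda=1-\lambda^\sigma w_1Z_\lambda$.
\begin{enumerate}
\item[(i)] For large $\lambda$ there is a curve $\tilde\gamma_\lambda$ such that $(\tilde\gamma_\lambda;w_2,\dots,w_m,\tilde w_\lambda)$ is admissible, and $\tilde\gamma_\lambda\to\gamma$ in $C^s$.
\item[(ii)] Let $f$ be holomorphic near $\bar B$ and vanish to order at least $N$ on $\gamma$. For all integers $L\ge1$ and $l\ge0$,
$$\|f\tilde w_\lambda^L-f\|_{C^l(\bar B)}=O\big(\lambda^{\,l+(\sigma-\frac12)L-\frac N2}\big)\quad\text{as }\lambda\to\infty.$$
\end{enumerate}
\end{Pro}

\begin{proof}
(i) Since $dT(\gamma')=1$ and $dw_j(\gamma')=0$, the functions $(T,w_1,\dots,w_m)$ are holomorphic coordinates near $\gamma$. By \eqref{imT}, $S$ is tangent to $\{\Im T=0\}$ along $\gamma$. Thus $(\Re T,w_1,\dots,w_m)$ are real analytic coordinates on $S$ near $\gamma$. Let $\Psi(t,\omega)$ be the point of $S$ with coordinates $(t,\omega,0,\dots,0)$. Then $\Psi(t,0)=\gamma(t)$, and $h:=\Im T\circ\Psi$ is $O(|\omega|^2)$.

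We substitute $t=\vartheta/\lambda$ and $\omega=\lambda^{-\sigma}e^{-i\vartheta}v$. The equation $\tilde w_\lambda\circ\Psi=0$ becomes
$$v\,E_\lambda(\vartheta,v)=1,\qquad E_\lambda=e^{-\lambda h}+e^{-i\vartheta}(Z_\lambda-e^{i\lambda T})\circ\Psi.$$
On $\R\times\{|v|\le2\}$ the function $\lambda h$ and each of its derivatives in $(\vartheta,v)$ is $O(\lambda^{1-2\sigma})$. The second term of $E_\lambda$ is exponentially small with all derivatives, by Cauchy's inequalities. Hence $E_\lambda\to1$ uniformly with all derivatives.

For large $\lambda$ the map $v\mapsto1/E_\lambda(\vartheta,v)$ is therefore a contraction of $\{|v-1|\le\frac12\}$. Its fixed point $v_\lambda(\vartheta)$ has period $2\pi\lambda$. By the implicit function theorem it is real analytic, and each of its derivatives is bounded independently of $\lambda$. Set
$$\tilde\gamma_\lambda(t)=\Psi\big(t,\lambda^{-\sigma}e^{-i\lambda t}v_\lambda(\lambda t)\big).$$
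As a function of $\vartheta=\lambda t$, the difference $\lambda^\sigma(\tilde\gamma_\lambda-\gamma)$ is bounded with each derivative, uniformly in $\lambda$. So $\|\tilde\gamma_\lambda-\gamma\|_{C^s}\lesssim\lambda^{s-\sigma}\to0$. As $s\ge1$, for large $\lambda$ the curve $\tilde\gamma_\lambda$ is embedded and has $\beta>0$.

The functions $w_2,\dots,w_m,\tilde w_\lambda$ vanish on $\tilde\gamma_\lambda$. In the coordinates $(T,w)$ we have
$$-\lambda^{-\sigma}\partial_{w_1}\tilde w_\lambda=e^{i\lambda T}+O(e^{-c\lambda}),$$
and the modulus of the right side tends to $1$ on $\tilde\gamma_\lambda$. Hence their differentials are independent there.

(ii) The difference is a fixed linear combination of the functions $\lambda^{\sigma j}fw_1^jZ_\lambda^j$ with $1\le j\le L$. By \eqref{gauss}, for $|z|\le1+1/\lambda$ these are bounded by a constant times
$$\lambda^{\sigma j}\sup_{t\ge0}t^{N+j}e^{-c\lambda t^2}\lesssim\lambda^{(\sigma-\frac12)j-\frac N2}.$$
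The largest exponent occurs for $j=L$. Cauchy's inequalities on balls of radius $1/\lambda$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We start from $\gamma_0(t)=(e^{it},0,\dots,0)$ and $w_j=z_{j+1}$ for $1\le j\le m$. Repeated use of Proposition~\ref{step}, with parameters $\lambda$ to be chosen, gives admissible systems $(\gamma_j;w_{j+1},\dots,w_{j+m})$. For a positive integer $\nu$ put
$$f_j=\prod_{k=1}^{j+m}w_k^{\nu+k}.$$
The last $m$ factors vanish on $\gamma_j$, so $f_j$ vanishes there to order at least $N_j=m(\nu+j+1)$. Also, $f_{j+1}=f_jw_{j+m+1}^{L_j}$ with $L_j=\nu+j+1+m$. We have
$$e_j:=\frac{N_j}2-\Big(\sigma-\frac12\Big)L_j=\Big(\frac n2-\sigma\Big)(\nu+j+1)-m\Big(\sigma-\frac12\Big).$$
Since $\sigma<\frac n2$, we can fix $\nu$ so that $e_0>0$, and then $e_j$ increases to $\infty$. Let $l_j\ge0$ be the largest integer smaller than $e_j$. Given $\epsilon>0$, Proposition~\ref{step} allows us to choose $\lambda$ at each step so that
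$$\|f_{j+1}-f_j\|_{C^{l_j}(\bar B)}+\|\gamma_{j+1}-\gamma_j\|_{C^s}\le2^{-j}\epsilon.$$
Then $f_j\to f$ in $C^\infty(\bar B)$ and $\gamma_j\to\gamma$ in $C^s$. If $\epsilon$ is small, $f\not\equiv0$ and $\gamma$ is an embedded transversal curve in $S$. Finally $N_j\to\infty$, so for every multi-index $\alpha$
$$\partial^\alpha f(\gamma(t))=\lim_j\partial^\alpha f_j(\gamma_j(t))=0.\qedhere$$
\end{proof}

\section{End of proof of Theorem~\ref{main}}
Let $M$ have codimension $d$. Near a given point, taken as the origin, we choose coordinates $(x+iy,w)\in\C^d\times\C^{n-d}$ in which $M$ is defined by $r:=y-h(x,w)=0$, with $h(0)=0$ and $dh(0)=0$. For an open cone $\Gamma\subset\R^d$, let $W_\Gamma$ be the set of points near $0$ where $r\in\Gamma$. We write $\Gamma'\Subset\Gamma$ if $\overline{\Gamma'}\setminus\{0\}\subset\Gamma$. The manifold $M$ is \emph{minimal} at $0$ if no smooth submanifold $O\subset M$ through $0$, of smaller dimension, satisfies $T^cM|_O\subset TO$.

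We use three classical facts on a continuous CR function $f$ on a smooth generic manifold $M$.
\begin{enumerate}
\item[(A)] Locally $f$ is a uniform limit of holomorphic polynomials (Baouendi--Treves \cite{BT81}).
\item[(B)] If $d\ge1$ and $M$ is minimal at $0$, then $f$ extends holomorphically to some nonempty wedge $W_\Gamma$, continuously up to $M$ (Tumanov \cite{Tu88}).
\item[(C)] An integral curve of a smooth section of $T^cM$ is either contained in $\supp f$ or disjoint from it (Treves \cite[Chapter II]{Tr92}).
\end{enumerate}

We first check that flatness passes from $M$ to the wedge.

\begin{Lem}\label{transfer}
Let $F$ be holomorphic in $W_\Gamma$ and continuous up to $M$, and let $\gamma\subset M$ be an arc through $0$. If $F|_M$ is flat along $\gamma$, then so is $F|_{W_{\Gamma'}}$ near $0$, for any $\Gamma'\Subset\Gamma$.
\end{Lem}

\begin{proof}
Extend $h$ to a smooth map $\tilde h(\zeta,w)$, $\zeta\in\C^d$, with $\partial_{\bar\zeta}\tilde h$ flat along $\{\Im\zeta=0\}$. Put $\Phi(\zeta,w)=(\zeta+i\tilde h(\zeta,w),w)$. Then $d\Phi(0)$ is the identity, $\Phi$ maps $\{\Im\zeta=0\}$ onto $M$, and
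$$r\circ\Phi=\Im\zeta+O(|(\zeta,w)|\,|\Im\zeta|).$$
Take $\Gamma'\Subset\Gamma''\Subset\Gamma$. A point $P\in W_{\Gamma'}$ close to $0$ has the form $\Phi(x+ite,w)$, with $e\in\Gamma''$, $|e|=1$ and $0<t\le2\dist(P,M)$. Put $\eta=10\dist(P,\gamma)$, so that $t\le\eta/5$, and consider
$$G(\tau)=F(\Phi(x+\tau e,w)),\qquad\tau\in\Delta_\eta^+.$$
The point $\Phi(x+\tau e,w)$ is the center of a ball of radius $\approx\Im\tau$ in $W_\Gamma$, and $F$ is bounded near $0$. So $|\partial F|\lesssim1/\Im\tau$ at this point, and $|\partial_{\bar\tau}G|\le C_l\eta^l$ for every $l$, uniformly in $P$.

Let $G_1$ be the Cauchy transform of $\partial_{\bar\tau}G$ over $\Delta_\eta^+$. It is continuous and $O(\eta^l)$. The function $G-G_1$ is holomorphic, uniformly bounded, and $O(\eta^l)$ on the diameter. The harmonic measure of the diameter at $it$ is at least $\frac12$. By the two constants theorem, $|F(P)|=|G(it)|\le C_l'\,\eta^{l/2}$.
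\end{proof}

\begin{Pro}\label{orbit}
Let $M$ and $\Lambda$ be as in Theorem~\ref{main}, and let $f$ be a continuous CR function which is flat along $\Lambda$. Through each $q\in\Lambda$ there is a submanifold $O\subset M$ with $T^cM|_O\subset TO$ on which $f$ vanishes.
\end{Pro}

\begin{proof}
Take $q=0$, and suppose first that $M$ is minimal at $0$. We show that $f=0$ near $0$. If $d=0$, then $f$ is holomorphic and this is clear. Otherwise let $F$ be the extension to $W_\Gamma$ given by (B). Choose independent linear forms $\phi_1,\dots,\phi_d$ on $\R^d$ such that $\Gamma'=\{\phi_1<0,\dots,\phi_d<0\}\Subset\Gamma$, and put $\rho_j=\phi_j\circ r$.

The linear map $v\mapsto dr(0)(iv)$ from $T_0M$ to $\R^d$ has kernel $T_0^cM$, and so it is onto. Since $\Lambda$ is noncharacteristic, its restriction to $T_0\Lambda$ is onto as well. Hence $\Lambda$ contains a $C^s$ arc $\gamma$ through $0$ which satisfies \eqref{inward}. The function $f$ is flat along $\gamma$. By Lemma~\ref{transfer}, so is $F$ in the connected wedge
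$$\{|(x,w)|<\epsilon,\ |r|<\epsilon,\ r\in\Gamma'\}.$$
Theorem~\ref{wedge}, case (a) or (b), gives $F=0$ there. Thus $f=0$ near $0$.

In general, let $O$ be a smooth submanifold of $M$ through $0$ of least dimension with $T^cM|_O\subset TO$. It is a CR manifold with $T^cO=T^cM|_O$, and it is minimal at $0$. It meets $\Lambda$ transversally in $M$, and $\Lambda\cap O$ is a noncharacteristic $C^s$ submanifold of $O$ along which $f|_O$ is flat. By (A), $f|_O$ is CR. A complex linear projection onto $T_0O+iT_0O$ maps $O$, near $0$, CR diffeomorphically onto a generic submanifold of some $\C^{n'}$ with $n'\le n$. Its codimension is at most $d$. The first part of the proof applies to it, and gives $f=0$ on $O$ near $0$.
\end{proof}

The size of $O$ need not be locally uniform in $q$. A category argument removes this difficulty.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $p\in\Lambda$ and smooth real vector fields $X_j$ which form a basis of $T^cM$ near $p$. For $q$ in a neighborhood $\Lambda_0$ of $p$ in $\Lambda$, and for $|t|<t_0$, put
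$$E(q,t)=\exp\Big(\sum_jt_jX_j\Big)q.$$
Since $\Lambda$ is noncharacteristic, $E$ is a $C^1$ submersion into $M$ at each point $(q,0)$. The sets
$$\Lambda_\nu=\{q\in\Lambda_0:\ f(E(q,t))=0\text{ for }|t|<t_0/\nu\},\qquad\nu\ge1,$$
are closed in $\Lambda_0$, and they cover it by Proposition~\ref{orbit}. By Baire's theorem the union of their interiors is dense in $\Lambda_0$.

If $q$ belongs to this union, then $f$ vanishes near $q$ in $M$, because $E$ is a submersion. By (C) we then have $f(E(q,t))=0$ for all $|t|<t_0$. By continuity this holds for every $q\in\Lambda_0$. The image of $E$ contains a neighborhood of $p$ in $M$, so $f$ vanishes near $p$.
\end{proof}

The question of \cite{BT88} is also posed for locally integrable structures, for which we refer to \cite{Tr92}. In that setting a submanifold is noncharacteristic if none of its nonzero conormals is characteristic.

\begin{Cor}
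A continuous solution of a smooth locally integrable structure which is flat along a smooth noncharacteristic submanifold $\Lambda$ vanishes in a neighborhood of $\Lambda$.
\end{Cor}

\begin{proof}
We add variables, as in Marson \cite{M92}. At a point of $\Lambda$ there are coordinates $(z,u,t)\in\C^\nu\times\R^d\times\R^e$ in which the first integrals are $z$ and $u+i\phi(z,u,t)$, with $\phi$ real, $\phi(0)=0$ and $d\phi(0)=0$. The characteristic covectors at $0$ are spanned by the $du_j$. The map
$$(z,u,t,t')\mapsto(z,\,u+i\phi(z,u,t),\,t+it'),\qquad t'\in\R^e,$$
parametrizes a generic manifold $M$ with $T_0^cM=\{du=0\}$. So $\Lambda\times\R^e$ is noncharacteristic in $M$ near $0$. By \cite{BT81}, a continuous solution is locally a uniform limit of polynomials in the first integrals. It therefore defines a CR function on $M$, independent of $t'$ and flat along $\Lambda\times\R^e$. Theorem~\ref{main} applies to this function. (If $M$ lies in $\C$, we replace it by $M\times\C$.)
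\end{proof}

\end{document}
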